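\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cZ{{\mathcal Z}}
\def\fg{\hat{\mathfrak g}}
\def\fl{\hat{\mathfrak l}}
\def\fm{\hat{\mathfrak m}}
\def\fp{\hat{\mathfrak p}}
\def\fq{\hat{\mathfrak q}}
\def\fh{{\mathfrak h}}

\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\IndCoh}{\operatorname{IndCoh}}
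\newcommand{\RG}{\mathrm{R}\Gamma}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\begin{document}
\title[The categorical correspondence in families]{Parabolic induction and the categorical local Langlands correspondence in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived category of smooth representations of $\GL_n(F)$ ($F$ a $p$-adic field), with coefficients in any Noetherian $\ZZ[\mu_{4p^\infty},\frac1p]$-algebra, embeds fully faithfully into ind-coherent sheaves on the stack of Langlands parameters. The embedding is compatible with parabolic induction and takes the Gelfand--Graev representation to the structure sheaf. This extends the theorem of Helm and Moss from the center of the category to the category itself, with no restriction on $n$, $p$ or $\ell\neq p$. We deduce it from a criterion valid for all quasi-split groups, which also applies to the principal series of every such group.
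\end{abstract}

\maketitle

\section{Introduction}

A category of modules is determined by the morphisms between a set of projective generators. Its center retains only a small part of this information, namely the endomorphisms that commute with everything else.

In~\cite{HM}, building on~\cite{He1,He2}, Helm and Moss determine the center of the category of smooth $W(k)[\GL_n(F)]$-modules, where $F$ is a $p$-adic field and $k$ is algebraically closed of characteristic $\ell\ne p$. This center is the endomorphism ring of the Gelfand--Graev representation $\Gamma$. They show that the local Langlands correspondence identifies it with the ring of functions on the stack $\cX_{\GL_n}$ of Langlands parameters:
\begin{equation}\label{eq:HM}
\End(\Gamma)\cong\End(\cO_{\cX_{\GL_n}}).
\end{equation}
The same statement is conjectured for every quasi-split group in~\cite{DHKM3}, where it is proved for symplectic, unitary and odd orthogonal groups after inverting finitely many primes.

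Conjectures of Hellmann~\cite{Hel} (in characteristic zero), Zhu~\cite{Zhu1} and Fargues--Scholze~\cite{FS} predict that \eqref{eq:HM} comes from a fully faithful functor, defined on all smooth representations and taking $\Gamma$ to $\cO$. In characteristic zero, an embedding for $\GL_n$ was constructed by Ben-Zvi, Chen, Helm and Nadler~\cite{BZCHN}. Helm, Solleveld and Xu~\cite{HSX} treat the generic blocks of many other groups, and Hansen and Mann~\cite{HaMa} prove the Fargues--Scholze conjecture for $\GL_n$ under a hypothesis on Eisenstein series, both again in characteristic zero. For modular coefficients, Zhu~\cite{Zhu2} treats the unipotent block over $\overline\FF_\ell$, under restrictions on $\ell$. Dat and Fintzen~\cite{DF} deduce an embedding for $\GL_n$ over $\overline\FF_\ell$ when $p$ and $\ell$ both exceed $n$; they leave open its compatibility with parabolic induction and with $\Gamma$. All of these results are over fields, so none of them contains the integral statement \eqref{eq:HM}.

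The purpose of this paper is to construct the embedding integrally. Let $A$ be any Noetherian algebra over $\ZZ[\mu_{4p^\infty},\frac1p]$. We show (Theorem~\ref{thm:GL}) that for all $n$ and $F$ there is a fully faithful functor
$$\cL: D(\Rep_A\GL_n(F))\longrightarrow\IndCoh(\cX_{\GL_n,A})$$
that takes $\Gamma$ to $\cO$, induces \eqref{eq:HM}, and turns parabolic induction into spectral Eisenstein series. We also obtain a description of the abelian category, as modules over an explicit algebra of operators on functions of Langlands parameters (Corollary~\ref{cor:algebra}).

The isomorphism \eqref{eq:HM} is an input to the proof. In fact we show, for any quasi-split $G$, that the analogue of \eqref{eq:HM} for a collection of Levi subgroups $M$, together with the expected zeros and poles of Shahidi's local coefficients, implies such an embedding on the subcategory generated by the parabolic inductions of the Gelfand--Graev representations of these $M$ (Theorem~\ref{thm:criterion}). For the maximal torus both hypotheses are known. We therefore get an integral embedding for the principal series of every quasi-split group, in every depth and residue characteristic (Theorem~\ref{thm:ps}). In depth zero this computes the pro-$p$ Iwahori--Hecke algebra as the derived endomorphism ring of a coherent Springer sheaf, as predicted in~\cite[\S4]{Zhu1}.

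We do not prove the Fargues--Scholze equivalence, which involves all strata of $\operatorname{Bun}_G$, and we do not compare $\cL$ with their spectral action.

The proof compares the projective representations $\Pi_P=i_Pr_P\Gamma$ with the direct images $\cS_P$ of the structure sheaves of the stacks of parabolic parameters. In section~\ref{sec:GG} we show that all morphisms between the $\Pi_P$ are built from three kinds of elementary maps. Section~\ref{sec:stacks} defines the corresponding maps between the $\cS_P$, and section~\ref{sec:geom} shows that $\RHom(\cS_P,\cS_Q)$ lies in degree zero and has a Bruhat filtration. In section~\ref{sec:gamma} we evaluate both families of morphisms at general complex points, where they become matrices with products of $\gamma$-factors as entries. The main results are deduced in section~\ref{sec:main}.

Several of the ideas come from elsewhere. Identifying a convolution algebra through ``splits'' and ``merges'' in a faithful representation is the method used for quiver Schur algebras in~\cite{SW}. The weight argument of section~\ref{sec:geom} is of the kind familiar from~\cite{HL}. The determinants \eqref{eq:tau} are essentially those by which $\gamma$-factors are interpolated in~\cite{HM2}, and local coefficients in families are studied systematically in~\cite{GK}.

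\section{Gelfand--Graev representations and parabolic induction}\label{sec:GG}

Let $F$ be a finite extension of $\QQ_p$ with residue field of order $q$. The ring $\Lambda_0=\ZZ[\mu_{4p^\infty},\frac1p]\subset\CC$ contains $\sqrt q$. It is a Dedekind domain, since every prime $\ell\neq p$ is finitely decomposed and finitely ramified in its fraction field. Until section~\ref{sec:main} the coefficient ring is a Dedekind subring $\Lambda$ of $\CC$ containing $\Lambda_0$. Haar measures on unipotent groups are chosen so that compact open subgroups have volume in $p^{\ZZ}$.

Let $G$ be a quasi-split connected reductive group over $F$, with a pinning whose Borel subgroup is $B=TU$. We use the same letter for a group and its $F$-points. Parabolic and Levi subgroups are defined over $F$ and contain $T$, and we always write $P=MN_P$ and $Q=LN_Q$. Normalized induction and restriction are denoted $i_P$ and $r_P$. The pinning and an additive character of $F$ define a generic character $\psi$ of $U$. We put $\Gamma=\cInd_U^G\psi$, and define $\Gamma_M$ in the same way for standard $M$, and by conjugation for the others. We use the following known facts.

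\begin{enumerate}
\item[(a)] One has $r_P\Gamma\cong\Gamma_M$ for every $P$ with Levi subgroup $M$. For $P$ opposite to a standard parabolic this is~\cite[Theorem 2.2]{BH}, whose proof by the Bruhat decomposition works over $\Lambda$. The general case follows by conjugating with Tits representatives, which respect the pinnings of standard Levi subgroups.
\item[(b)] The representation $\Gamma_M$ is projective, and its summands of bounded depth are finitely generated (\cite{DHKM3}; see~\cite{He1} for general linear groups). The Bernstein center identifies $\End(\Gamma_M\otimes\CC)$ with the ring $\cO(\Omega_M)$ of regular functions on the variety $\Omega_M$ of generic supercuspidal supports of $M$~\cite{BH}.
\item[(c)] The inclusion $\sigma\to r_{\bar P}i_P\sigma$ given by the open Bruhat cell is the unit of an adjunction between $i_P$ and $r_{\bar P}$. This is Bernstein's second adjointness, proved over $\ZZ[\frac1p]$ in~\cite{Dat2,DHKM2}.
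\end{enumerate}

Put $E_M=\End_M(\Gamma_M)\subset\cO(\Omega_M)$ and
$$\Pi_P=i_Pr_P\Gamma.$$
Conjugate parabolic subgroups give canonically isomorphic $\Pi_P$. The ring $E_M$ acts on $\Pi_P$, and $\Hom_G(\Gamma,\Pi_P)=E_M$ by Frobenius reciprocity.

Let $P\subset Q$. Applying $i_Q$ to the unit $r_Q\Gamma\to i^L_{P\cap L}r_P\Gamma$ gives the {\em split}
$$s:\Pi_Q\to\Pi_P.$$
Let $P^-\subset Q$ be the parabolic subgroup for which $P^-\cap L$ is opposite to $P\cap L$. By (a) there is an isomorphism $\theta:r_P\Gamma\to r_{P^-}\Gamma$. By (c) it corresponds to a map $m^L:i^L_{P\cap L}r_P\Gamma\to r_Q\Gamma$ such that
\begin{equation}\label{eq:counit}
\Hom_M(\sigma,r_P\Gamma)\to\Hom_L(i^L_{P\cap L}\sigma,r_Q\Gamma),\qquad f\mapsto m^L\circ i^L_{P\cap L}(f),
\end{equation}
is bijective for every $\sigma$. Conversely, any $m^L$ with this property comes from some $\theta$. We call
$$m=i_Q(m^L):\Pi_P\to\Pi_Q$$
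a {\em merge}. It is unique up to a unit of $E_M$, and a composite of merges is a merge.

Consider $x=sm:\Pi_P\to\Pi_Q\to\Pi_{P^-}$. The value $(x\phi)(1)$ depends only on $\phi|_Q$. By the description of the unit in (c),
\begin{equation}\label{eq:cross}
(x\phi)(1)=\theta\int_{N_{P^-}\cap L}\phi(u)\,du\qquad\text{if $\phi|_Q$ is supported in $PP^-$.}
\end{equation}

Now let $P$ and $Q$ be arbitrary. The parabolic subgroups $P_0=(P\cap Q)N_P$ and $P_k=(P\cap Q)N_Q$ have Levi subgroup $M\cap L$ and intersection $P\cap Q$. Join them by a minimal gallery $P_0,P_1,\dots,P_k$ of parabolic subgroups with this Levi subgroup, and let $Q_i$ be generated by $P_{i-1}$ and $P_i$. We get a chain
\begin{equation}\label{eq:chain}
P\supset P_0\subset Q_1\supset P_1\subset\dots\subset Q_k\supset P_k\subset Q,
\end{equation}
in which $P_{i-1}$ and $P_i$ are opposite maximal parabolic subgroups of $Q_i$. By minimality each $P_i$ contains $P\cap Q$, and the sets of absolute roots satisfy
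\begin{equation}\label{eq:roots}
\Sigma(Q)\setminus\Sigma(P)=\bigl(\Sigma(Q)\setminus\Sigma(P_k)\bigr)\sqcup\bigsqcup_{i=1}^k\bigl(\Sigma(Q_i)\setminus\Sigma(P_{i-1})\bigr).
\end{equation}

\begin{lemma}\label{lem:BS}
The product map of varieties
$$P\times^{P_0}Q_1\times^{P_1}\dots\times^{P_{k-1}}Q_k\times^{P_k}Q\longrightarrow G$$
has image $\overline{PQ}$. The preimage of $PQ$ is the $P\times Q$-orbit of $(1,\dots,1)$, and it maps isomorphically to $PQ$.
\end{lemma}
\begin{proof}
The source is irreducible and proper over $G$, and by \eqref{eq:roots} it has the same dimension as $PQ$. The stabilizer of $(1,\dots,1)$ is $P\cap Q$, so its orbit maps isomorphically to $PQ$ and is open and dense. The image of the complement is $P\times Q$-stable and of smaller dimension, so it does not meet $PQ$.
\end{proof}

Choose merges along \eqref{eq:chain}, and let $x_i=sm:\Pi_{P_{i-1}}\to\Pi_{Q_i}\to\Pi_{P_i}$. For $f\in E_{M\cap L}$, acting on $\Pi_{P_k}$, put
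\begin{equation}\label{eq:word}
b_{P,Q}(f)=m\circ f\circ x_k\circ\dots\circ x_1\circ s:\Pi_P\to\Pi_Q.
\end{equation}
Let $w_1,\dots,w_r$ be Weyl group elements representing $P\backslash G/Q$. Put $Q^j=w_jQw_j^{-1}$, with Levi subgroup $L^j$, and recall that $\Pi_{Q^j}=\Pi_Q$.

\begin{prop}\label{prop:autbasis}
For any choice of galleries and merges, the map
$$\bigoplus_{j=1}^rE_{M\cap L^j}\to\Hom_G(\Pi_P,\Pi_Q),\qquad(f_j)\mapsto\sum_jb_{P,Q^j}(f_j),$$
is bijective.
\end{prop}
\begin{proof}
Number the double cosets so that $Pw_1Q\cup\dots\cup Pw_jQ$ is closed for each $j$, and let $F_j\subset\Pi_P$ consist of the functions vanishing on this set. Say that $a:\Pi_P\to\Pi_Q$ has order at most $j$ if $(a\phi)(1)=0$ for all $\phi\in F_j$. Such an $a$ has a symbol in $\Hom_L(r_Q(F_{j-1}/F_j),r_Q\Gamma)$, which vanishes exactly when $a$ has order at most $j-1$. It suffices to show that $b_{P,Q^j}(f)$ has order at most $j$, and that its symbol depends bijectively on $f$. After conjugating $Q$ we may assume $w_j=1$.

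Let $\phi\in F_{j-1}$, so that its support meets $\overline{PQ}$ only in $PQ$. Let $s:\Pi_P\to\Pi_{P_0}$ be the split. The geometric lemma~\cite{BZ} says that, up to a modulus character, the formula
$$I(\phi)(l)=\int_{(N_Q\cap P)\backslash N_Q}(s\phi)(ul)\,du\qquad(l\in L)$$
identifies $r_Q(F_{j-1}/F_j)$ with $i^L_{P\cap L}r_{P_0}\Gamma$.

Put $\phi_i=x_i\cdots x_1s\phi$. Its support lies in $Q_i\cdots Q_1\operatorname{supp}\phi$. Suppose that $g\in Q_{i+1}\cdots Q_kQ$ and $y\in Q_i$ satisfy $\phi_{i-1}(yg)\neq0$. Then $y$ is the $Q_i$-coordinate of a point of the variety in Lemma~\ref{lem:BS} that maps into $\operatorname{supp}\phi$. This point lies in the open orbit, so $y\in P_{i-1}P_i$. Hence \eqref{eq:cross} applies at every stage of the computation of $\phi_k|_Q$. By \eqref{eq:roots} the iterated integral is the one defining $I$, so
$$\phi_k|_L=\theta_k\cdots\theta_1\circ I(\phi).$$
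This vanishes for $\phi\in F_j$. Since $P_k\cap L=P\cap L$, the symbol of $b_{P,Q}(f)$ is $m^L\circ i^L_{P\cap L}(f\theta_k\cdots\theta_1)$. We conclude by \eqref{eq:counit}.
\end{proof}

\section{Stacks of Langlands parameters}\label{sec:stacks}

Let $I_F\supset I_F^+$ be the inertia and wild inertia subgroups of $W_F$. Choose an arithmetic Frobenius $\Phi$ and a generator $t$ of tame inertia in $W_F/I_F^+$, so that $\Phi t\Phi^{-1}=t^q$. As in~\cite{DHKM1}, let $W\subset W_F$ be the preimage of the discrete group that they generate. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements.

Let $\hat G$ be the pinned dual group over $\Lambda$. For a parabolic subgroup $P$, let $\hat P\subset\hat G$ be the parabolic subgroup whose roots are the {\em negatives} of the coroots of $P$. Thus $\fg/\fp$ is the representation of ${}^LM$ that occurs in the Langlands--Shahidi method. The same passage to the opposite parabolic appears in~\cite{Hel}.

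Let $H\subset\hat G$ be one of the groups $\hat M$, $\hat P$ or $\hat P\cap\hat Q$, with Lie algebra $\fh$. We write $X_H$ for the derived scheme of continuous cocycles $W\to H$, and $\cX_H=X_H/H$; see~\cite{Zhu1}. We abbreviate $\cX_{\hat P}$ to $\cX_P$, and similarly for the other dual groups. For a small open subgroup $K\subset I_F^+$ that is normal in $W_F$, the cocycles trivial on $K$ form an open and closed affine subscheme $X_H^K$. These exhaust $X_H$, and finiteness statements below refer to one such piece at a time.

If $V$ is a vector bundle with an action of $W$, its invariants $V^+$ under $I_F^+$ form a direct summand. The cohomology of $V$ is computed by the complex
$$C^\bullet(V):\quad V^+\xrightarrow{(\Phi-1,\;t-1)}V^+\oplus V^+\xrightarrow{(1-t^q,\;\Phi-[q]_t)}V^+,$$
where $[q]_t=1+t+\dots+t^{q-1}$. The tangent complex of $\cX_H$ is $C^\bullet(\fh)[1]$. We put
\begin{equation}\label{eq:tau}
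\tau(V)=\frac{\det(\Phi-[q]_t\mid V^+)}{\det(\Phi-1\mid V^+)}.
\end{equation}

Suppose that $V$ is a complex representation on which inertia has finite image. We have $(\Phi-[q]_t)(t-1)=(t^q-1)(\Phi-1)$, and $t^q$ is conjugate to $t$. So the complement of $V^{I_F}$ in $V^+$ contributes $1$ both to $\det[q]_t$ and to $\tau$, and
\begin{equation}\label{eq:taugamma}
\det([q]_t\mid V^+)=q^{\dim V^{I_F}},\qquad \tau(V)=\frac{\det(\Phi-q\mid V^{I_F})}{\det(\Phi-1\mid V^{I_F})}.
\end{equation}
As a function of an unramified twist, $\tau(V)$ therefore has the same zeros and poles as $L(0,V)/L(1,V^\vee)$, and hence as $\gamma(0,V)^{-1}$.

Put $R_M=H^0(\cX_M,\cO)$. We use two further known facts.
\begin{enumerate}
\item[(d)] The derived scheme $X_M$ is classical, reduced and flat over $\Lambda$. The complex points of its GIT quotient are the conjugacy classes of semisimple parameters~\cite{DHKM1,Zhu1}. In particular, an element of $R_M$ is determined by its values on these.
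\item[(e)] If the order of $\pi_1(\hat M)_{\rm tors}$ is invertible in $\Lambda$, then $H^i(\cX_M,\cO)=0$ for $i>0$. This is~\cite[Theorem VIII.3.6]{FS} over $\ZZ_\ell$, and follows over $\Lambda$ by flat base change.
\end{enumerate}

For dualizing complexes of derived schemes we refer to~\cite[Chapter 6]{Lurie}. We will only apply $f^!$ to complexes that are bounded below.

\begin{lemma}\label{lem:omega}
The stack $\cX_H$ is quasi-smooth. If $H\subset H'$ and $f:\cX_H\to\cX_{H'}$ is the induced map, then $f^!\cO$ is a trivial line bundle in degree zero. It has a generator $\eta_{H,H'}$ with the following property. Let $\varphi$ be a complex point of $\cX_H$ such that $\cX_{H'}$ is smooth at $\varphi$ and neither determinant in $\tau(\fh'/\fh)$ vanishes. Then $f$ is \'etale at $\varphi$, and under the resulting identification $f^!\cO=\cO$ the value of $\eta_{H,H'}$ at $\varphi$ is $\tau(\fh'/\fh)$.
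\end{lemma}
\begin{proof}
Let $\tilde W$ be the pullback of $W/K\to\langle\Phi,t\rangle$ to the free group on $\Phi$ and $t$. It has cohomological dimension one over $\Lambda$, so its cocycles modulo $H$ form a smooth stack. The relation $\Phi t\Phi^{-1}t^{-q}$ lifts to the kernel of $\tilde W\to W/K$, which centralizes $I_F^+/K$. Its value is thus a section of the centralizer of wild inertia, a smooth group scheme with Lie algebra $\fh^+$. The stack $\cX_H^K$ is the derived locus where this section equals the unit section.

Hence $\cX_H$ is quasi-smooth of virtual dimension zero. The adjunction formula identifies its dualizing complex with the determinant of its cotangent complex, and on the smooth locus this is the usual identification. It follows that $f^!\cO\cong\det C^\bullet(\fh'/\fh)^{-1}$. This line bundle is trivialized by cancelling the outer terms of $C^\bullet$ against the middle one.

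At a point as in the statement, $C^\bullet(\fh'/\fh)$ is acyclic, so $f$ is \'etale. The two trivializations differ by the determinant of this acyclic complex, which is $\pm\tau(\fh'/\fh)$. The sign depends only on the ranks of the bundles involved, and we absorb it into the generator.
\end{proof}

In the diagram $\cX_M\xleftarrow{\alpha}\cX_P\xrightarrow{\beta}\cX_G$, the map $\alpha$ is quasi-smooth and $\beta$ is proper. Put
$$\Eis_P=\beta_*\alpha^*,\qquad\cS_P=\Eis_P(\cO)=\beta_*\cO_{\cX_P}.$$
The complex $\cS_P$ is bounded and coherent, and depends only on the conjugacy class of $P$. The ring $R_M$ acts on it through $\alpha^*$. For $P\subset Q$ let $f:\cX_P\to\cX_Q$ be the induced proper map. The unit $\cO\to f_*\cO$ gives a {\em split} $s:\cS_Q\to\cS_P$. The trace $f_*f^!\cO\to\cO$, together with $\eta_{\hat P,\hat Q}$, gives a {\em merge} $m:\cS_P\to\cS_Q$. Formula \eqref{eq:word} now defines morphisms
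$$\hat b_{P,Q}(f):\cS_P\to\cS_Q\qquad(f\in R_{M\cap L}).$$

\section{A geometric lemma for Langlands parameters}\label{sec:geom}

Fix $P$ and $Q$. Let $\cZ=\cX_P\times_{\cX_G}\cX_Q$ be the derived fiber product, let $\pi:\cZ\to\cX_Q$ be the projection, and put $\cK=\pi^!\cO$. Base change and adjunction give
$$\RHom(\cS_P,\cS_Q)=\RHom_{\cX_Q}(\pi_*\cO_\cZ,\cO)=\RG(\cZ,\cK).$$
Forgetting the cocycle gives a map $\epsilon:\cZ\to\hat P\backslash\hat G/\hat Q$. Its image meets only the $W$-stable double cosets, which are those of $w_1,\dots,w_r$. Order all double cosets compatibly with closure, and number the $w_j$ accordingly. Let $\cZ_{\le j}$ be the preimage of the union of the double cosets up to that of $w_j$. For $H_j=\hat P\cap\hat Q^j$ there is a closed immersion $\cX_{H_j}\to\cZ\setminus\cZ_{\le j-1}$.

\begin{prop}\label{prop:geom}
Suppose that $H^i(\cX_{M\cap L^j},\cO)=0$ for all $i>0$ and all $j$. Then $\Ext^i(\cS_P,\cS_Q)=0$ for $i\neq0$, and $\Hom(\cS_P,\cS_Q)$ has a filtration with graded pieces $R_{M\cap L^j}$. An element of the $j$-th step with symbol $f\in R_{M\cap L^j}$ is supported on $\cZ_{\le j}$, and away from $\cZ_{\le j-1}$ it is the direct image of $f\eta_{H_j,\hat Q^j}$.
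\end{prop}
\begin{proof}
Filter $\RG(\cZ,\cK)$ by supports in the $\cZ_{\le j}$. We must show that the natural maps
\begin{equation}\label{eq:graded}
\RG(\cX_{M\cap L^j},\cO)\to\RG(\cX_{H_j},\cO)\xrightarrow{\ \eta\ }\RG_{\cZ_{\le j}}(\cZ\setminus\cZ_{\le j-1},\cK)
\end{equation}
are isomorphisms. We may assume $w_j=1$. Write $H=\hat P\cap\hat Q$, $M_0=M\cap L$ and $N=\fg/(\fp+\fq)$.

Let $\lambda$ be the sum of $W$-invariant cocharacters defining $\hat P$ and $\hat Q$. It is central in $\hat M_0$, has positive weights on the unipotent radical $U_H$ of $H$, and has negative weights on $N$. All weights below are $\lambda$-weights. We begin with three observations.

First, let $V$ be a bounded below complex of $H$-modules whose cohomology has weights $\le0$, and let $V_0$ be its part of weight zero. Then
\begin{equation}\label{eq:weights}
\RG(H,V)=\RG(\hat M_0,V_0).
\end{equation}
Indeed $\cO(U_H)/\Lambda$ has negative weights, so the standard complex computing $\RG(U_H,V)$ has weight zero part $V_0$, and only this part contributes to the cohomology of $\hat M_0$.

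Second, conjugation by $\lambda$ extends to an action of the monoid ${\mathbb A}^1$ contracting $H$ onto $\hat M_0$, and hence contracting $X_H$ onto $X_{M_0}$. So $S=\cO(X_H)$ has weights $\le0$, and $S_0=\cO(X_{M_0})$. By \eqref{eq:weights}, the first map in \eqref{eq:graded} is an isomorphism.

Third, a perfect graded $S$-module $V$ has weights bounded above, and its top weight part is the same as that of $V\otimes_SS_0$. Thus if a perfect complex on $\cX_H$ has negative weights after restriction to $X_{M_0}$, then its underlying complex of $H$-modules has negative weights.

We turn to the second map. The inclusion of $BH$ in $\hat P\backslash\hat G/\hat Q$ is a regular immersion with normal bundle $N$. Its derived preimage under $\epsilon$ is
$$\cZ'=(X_P\times_{X_G}X_Q)/H.$$
Let $\cK'$ be the $!$-restriction of $\cK$ to $\cZ'$. Pulling back the infinitesimal neighborhoods of $BH$ gives an exhaustive increasing filtration of the last term of \eqref{eq:graded}, with graded pieces
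\begin{equation}\label{eq:poles}
\RG\bigl(\cZ',(\Sym^aN^\vee)^\vee\otimes\cK'\bigr),\qquad a\ge0.
\end{equation}
The complexes involved are uniformly bounded below, so cohomology commutes with the colimit.

The map $\iota:\cX_H\to\cZ'$ is an isomorphism on classical truncations. Write $\tilde C^\bullet(V)$ for the fiber of $C^\bullet(V)\to V$; it has amplitude $[1,2]$. The tangent complex of $X_H$ is $\tilde C^\bullet(\fh)[1]$, and the complex $\fp\oplus\fq\to\fg$ has kernel $\fh$ and cokernel $N$. So the relative tangent complex of $\iota$ is $\tilde C^\bullet(N)[-1]$. Hence the conormal complex $\cN=\LL_\iota[-1]$ is perfect, lies in homological degrees $1$ and $2$, and has positive weights on $X_{M_0}$. In particular the ideal of $\iota$ is $1$-connective.

By Quillen's convergence theorem~\cite{Quillen}, the derived adic filtration of $\cO_{\cZ'}$ has $b$-connective $b$-th step, and graded pieces $\iota_*\Sym^b\cN$. Apply $\RHom(-,\cK')$ to it. Since $\cK'$ is bounded below, and $\iota^!\cK'\cong\cO$ by Lemma~\ref{lem:omega}, we obtain an exhaustive increasing filtration of $\cK'$ with graded pieces
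$$\iota_*(\Sym^b\cN)^\vee,\qquad b\ge0.$$
By the third observation, $(\Sym^aN^\vee)^\vee\otimes(\Sym^b\cN)^\vee$ has negative weights unless $a=b=0$. By \eqref{eq:weights}, the pieces \eqref{eq:poles} vanish for $a>0$, and the piece with $a=0$ is $\RG(\cX_H,\cO)$, as required.
\end{proof}

\section{General points and $\gamma$-factors}\label{sec:gamma}

Let $\cM$ be a set of Levi subgroups of $G$, stable under the Weyl group and under passage to smaller Levi subgroups. We impose two hypotheses. The first is the local Langlands correspondence in families for the members of $\cM$.

\begin{enumerate}
\item[(A)] For each $M\in\cM$, the order of $\pi_1(\hat M)_{\rm tors}$ is invertible in $\Lambda$, and we are given an isomorphism of $\Lambda$-algebras $R_M\cong E_M$. The resulting bijections between $\Omega_M$ and semisimple parameters are compatible with the Weyl group, with unramified twists, and with inclusions of Levi subgroups.
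\end{enumerate}

We identify $R_M$ with $E_M$, and write $\varphi_\sigma$ for the parameter of an irreducible quotient $\sigma$ of $\Gamma_M\otimes\CC$. Note that $\sigma$ is supercuspidal exactly when $\varphi_\sigma$ is irreducible, since both conditions say that the point does not come from a proper Levi subgroup.

The second hypothesis concerns only complex representations. Let $L$ be any Levi subgroup of $G$, and let $P$ be a maximal parabolic subgroup of $L$ whose Levi subgroup $M$ lies in $\cM$. Let $v:M\to\ZZ$ be the valuation of the determinant of the adjoint action on $\operatorname{Lie}N_P$. For $\sigma$ as above, let $\sigma_X$ be its twist by the character $X^v$, with values in $\CC[X^{\pm1}]$. By (a) and (b), both $\Hom_L(\Gamma_L,i_P\sigma_X)$ and $\Hom_L(\Gamma_L,i_{\bar P}\sigma_X)$ are free of rank one over $\CC[X^{\pm1}]$. The standard intertwining operator $J$~\cite[IV.1]{Wa} maps the first to the second by a rational function $c(\sigma,X)$, well defined up to a monomial.

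\begin{enumerate}
\item[(B)] For all such $L$, $P$ and $\sigma$, the functions $c(\sigma,X)^{-1}$ and $\gamma(0,(\fl/\fp)\circ\varphi_{\sigma_X})$ have the same zeros and poles on $\CC^\times$, with multiplicities.
\end{enumerate}

A map $\Gamma_L\to i_P\sigma$ is the same as a Whittaker functional on $i_P\sigma^\vee$, and the transpose of $J$ is the intertwining operator from $\bar P$ to $P$. Jacquet's functionals are regular and nowhere zero in $X$, so they are bases of the two lines above. Hence $c^{-1}$ is, up to a monomial, Shahidi's local coefficient~\cite{Sh2} for $(\bar P,\sigma_X^\vee)$, and (B) is its expected relation with Artin factors. For example, for the upper Borel subgroup of $\GL_2$ and $\sigma=\chi_1\otimes\chi_2$, the function $c$ has a pole at $\chi_1/\chi_2=1$ and a zero at $\chi_1/\chi_2=|\cdot|$, as does $\gamma(0,\chi_1/\chi_2)^{-1}$.

We assume (A) and (B) for the rest of this section. A {\em general point} is a pair $\xi=(M_\xi,\sigma_\xi)$, with $M_\xi\in\cM$ and $\sigma_\xi$ a supercuspidal point of $\Omega_{M_\xi}$ with parameter $\varphi_\xi$, such that:
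\begin{enumerate}
\item the stabilizer of $\sigma_\xi$ in $N_G(M_\xi)/M_\xi$ is trivial;
\item the representations parabolically induced from $\sigma_\xi$ are irreducible, and the standard intertwining operators between them have no pole;
\item neither determinant in $\tau(\fg/\fm_\xi)$ vanishes at $\varphi_\xi$.
\end{enumerate}
These conditions hold on a dense open set of unramified twists of any such pair.

For any parabolic subgroup $P$, let $\cF_P(\xi)$ be the finite set of conjugates of $P$ that contain $M_\xi$. Each $P'\in\cF_P(\xi)$ gives a point $\xi_{P'}\in\Omega_M$, by conjugating $P'$ to $P$. If $M\in\cM$, the points obtained in this way are dense in $\Omega_M$. We now attach matrices indexed by these sets to morphisms on both sides.

By (1), the finite map $\Omega_M\to\Omega_G$ is \'etale over $\xi$, with fiber $\cF_P(\xi)$. A morphism $a:\Pi_P\to\Pi_Q$ induces, on applying $\Hom_G(\Gamma\otimes\CC,-\otimes\CC)$, an $\cO(\Omega_G)$-linear map $\cO(\Omega_M)\to\cO(\Omega_L)$. Its fiber at $\xi$ is a matrix
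$$a_\xi:\CC^{\cF_P(\xi)}\to\CC^{\cF_Q(\xi)}.$$

\begin{lemma}\label{lem:etale}
The stack $\cX_G$ is smooth at $\varphi_\xi$. The map $\cX_P\to\cX_G$ is finite \'etale over a neighborhood of $\varphi_\xi$, with fiber $\cF_P(\xi)$.
\end{lemma}
\begin{proof}
By (3), $C^\bullet(\fg/\fm_\xi)$ is acyclic. A nonzero element of the dual of $H^2(W,\fm_\xi)$ would be a nilpotent element of $\fm_\xi$ scaled by $\varphi_\xi$. Its Jacobson--Morozov parabolic would be normalized by $\varphi_\xi$, contrary to irreducibility. This proves smoothness.

The identity component of the centralizer of $\varphi_\xi$ is the torus $Z=Z(\hat M_\xi)^{W,\circ}$. By semisimplicity, the tangent space to $(\hat G/\hat P)^{\varphi_\xi}$ at any point is the image of $\operatorname{Lie}Z$. So the $Z$-orbits in this projective scheme are open, hence closed, hence points. A parabolic subgroup fixed by $\varphi_\xi$ therefore contains $Z$, and meets $\hat M_\xi$ in a parabolic subgroup. By irreducibility it contains $\hat M_\xi$. It is then $W$-stable, so it is $\hat P'$ for some $P'\in\cF_P(\xi)$. At these points $C^\bullet(\fg/\fp')$ is acyclic by (3), so the proper map $\cX_P\to\cX_G$ is \'etale there.
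\end{proof}

Thus the fiber of $\cS_P$ at $\varphi_\xi$ is $\CC^{\cF_P(\xi)}$, and a morphism $a:\cS_P\to\cS_Q$ also has a matrix $a_\xi$. On both sides composition corresponds to matrix multiplication. On both sides $f\in R_M$, for $M\in\cM$, has the diagonal matrix with entries $f(\xi_{P'})$. On both sides a split has entry $1$ when $P'\subset Q'$ and $0$ otherwise. By Lemma~\ref{lem:omega}, the merge $\cS_P\to\cS_Q$ has matrix
\begin{equation}\label{eq:mergematrix}
m_\xi(Q',P')=\begin{cases}\tau(\fq'/\fp')(\varphi_\xi)&\text{if }P'\subset Q',\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{prop}\label{prop:galbasis}
Let $M,L\in\cM$. A morphism $\cS_P\to\cS_Q$ is determined by its matrices, and the map
$$\bigoplus_{j=1}^rR_{M\cap L^j}\to\Hom(\cS_P,\cS_Q),\qquad(f_j)\mapsto\sum_j\hat b_{P,Q^j}(f_j),$$
is bijective.
\end{prop}
\begin{proof}
Proposition~\ref{prop:geom} applies, by (e). Let $a$ lie in the $j$-th step of the filtration, with symbol $f$. Over $\varphi_\xi$ both $\cZ$ and $\cX_{H_j}$ are \'etale over $\cX_G$, and the entries of $a_\xi$ are the values of $a\in H^0(\cZ,\cK)$. So they vanish on pairs $(Q',P')$ in a relative position later than $w_j$. By Lemma~\ref{lem:omega}, on a pair in position $w_j$ we have
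\begin{equation}\label{eq:leading}
a_\xi(Q',P')=f(\xi_{(P'\cap Q')N_{Q'}})\;\tau\bigl(\fq'/(\fp'\cap\fq')\bigr)(\varphi_\xi).
\end{equation}
The last factor is nonzero. By (d) and density, the matrices of a morphism therefore determine its place in the filtration and its symbol. This proves the first claim.

For the second, it suffices to show that $\hat b_{P,Q^j}(f)$ has matrices of the shape just described. Its entry at $(Q',P')$ is a sum, over the chains
$$P'\supset P_0'\subset Q_1'\supset\dots\supset P_k'\subset Q'$$
whose terms contain $M_\xi$ and are conjugate to the corresponding terms of \eqref{eq:chain}, of
$$f(\xi_{P_k'})\;\tau(\fq'/\fp_k')\prod_{i=1}^k\tau(\fq_i'/\fp_{i-1}').$$
Apply Lemma~\ref{lem:BS} to $\hat G$. There is no such chain unless the position of $(Q',P')$ lies in the closure of $w_j$. If the position is $w_j$ there is exactly one, and it is conjugate to \eqref{eq:chain}. By \eqref{eq:roots} its contribution is \eqref{eq:leading}.
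\end{proof}

It remains to compare the merges. Hypothesis (B) determines their ratio only up to a constant on each complex component, and we must show that this ratio is a unit of the integral ring $R_M$. We use generic irreducibility in the following form~\cite[Theorem 5.1]{Dat1}: if $\bar\sigma$ is an irreducible representation of $M$ over an algebraically closed field of characteristic different from $p$, then the parabolic induction of its twist by the generic unramified character is absolutely irreducible. (The discrete cocompact subgroups required there exist because $F$ has characteristic zero.)

\begin{prop}\label{prop:merge}
Let $P\subset Q$, where $M\in\cM$ is a maximal proper Levi subgroup of $L$. Then there is a merge $\Pi_P\to\Pi_Q$ whose matrices are given by \eqref{eq:mergematrix}.
\end{prop}
\begin{proof}
Let $m$ be any merge. The induced map $\cO(\Omega_M)\to\cO(\Omega_L)$ is $\cO(\Omega_L)$-linear. So $m_\xi(Q',P')$ vanishes unless $P'\subset Q'$, and to compute the other entries we may assume $L=G$. Identify $r_P\Gamma$ and $r_{\bar P}\Gamma$ with $\Gamma_M$, compatibly with $\theta$.

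Let $\xi$ be a general point and $P'\in\cF_P(\xi)$. After conjugating $\xi$ we have $P'=P$. Let $\sigma$ be the fiber of $\Gamma_M\otimes\CC$ at $\xi_P$; it is irreducible by (b) and (2). The fibers at $\xi$ of $\Pi_P$ and $\Pi_{\bar P}$ are direct sums of irreducible representations, indexed by $\cF_P(\xi)$ and $\cF_{\bar P}(\xi)$. By \eqref{eq:cross}, the component $i_P\sigma\to i_{\bar P}\sigma$ of $x=sm$ agrees with $J$ on functions supported in the open cell, so it equals $J$. Hence $m_\xi(G,P)$ is the scalar by which $J$ acts on $\Hom_G(\Gamma,-)$.

We now interpolate this scalar. Let $R$ be the factor of $R_M$ given by a connected component of $\cX_M$, and let $\Gamma'$ be the corresponding summand of $\Gamma_M$. It is finitely generated and projective, and multiplication by the function $X^v$ identifies its twist $\Gamma'_X$ with $\Gamma'[X^{\pm1}]$. For $\bar u\in N_{\bar P}$, the value of $v$ on the $M$-component of an Iwasawa decomposition of $\bar u$ tends to $+\infty$ as $\bar u$ leaves compact sets. So the integral defining $J$ on $i_P\Gamma'_X$ converges $X$-adically, each coefficient being a finite sum. Applying $\Hom_G(\Gamma,-)$ and (a), we obtain an element
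$$c(X)\in R((X)).$$
At each complex point it specializes to the expansion of $c(\sigma,X)$, normalized so that $c(\sigma,1)=m_\xi(G,P)$ at general points.

Let $\tau(X)$ be $\tau(\fg/\fp)$ evaluated on the corresponding twist of the universal parameter. Its numerator and denominator lie in $R[X^{\pm1}]$. The cocharacter dual to $v$ has nonzero weights of one sign on $\fg/\fp$, so their extreme coefficients are among $\pm1$, $\det\Phi$ and $\pm\det[q]_t$. These are units; for the last, \eqref{eq:taugamma} shows that it is a root of a polynomial $\prod_i(Y-q^i)$. Thus $\tau(X)$ is a unit of $R((X))$, and we can write
$$u(X)=c(X)/\tau(X)=\sum_iu_iX^i,\qquad u_i\in R.$$
By (B) and \eqref{eq:taugamma}, $u(X)$ is a monomial at every complex point. Hence $u_iu_j=0$ for $i\ne j$. As $R$ is reduced with finitely many minimal primes, only finitely many $u_i$ are nonzero.

We claim that $u(1)$ is a unit. Let $R\to k$ be a map to an algebraically closed field, and let $\bar\sigma$ be an irreducible quotient of $\Gamma'\otimes_Rk$. Since $M$ is maximal, the generic unramified character of $M$ differs from $X^v$, over a larger field, by a character of $G$. So $i_P\bar\sigma_X$ is irreducible over $k((X))$. The operator $J$ is nonzero on functions supported in the open cell, so it is injective. As $\Hom_G(\Gamma,i_P\bar\sigma_X)\ne0$, the image of $c(X)$ in $k((X))$ is nonzero. Therefore exactly one $u_i$ is nonzero in $k$, and so is $u(1)$. This proves the claim.

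We have $m_\xi(G,P')=u(1)(\xi_{P'})\,\tau(\fg/\fp')(\varphi_\xi)$. Replacing $m$ by $m\circ u(1)^{-1}$ on each factor $R$ gives the required merge.
\end{proof}

\begin{cor}\label{cor:hom}
For $M,L\in\cM$ there is a unique bijection
$$\Hom_G(\Pi_P,\Pi_Q)\cong\Hom(\cS_P,\cS_Q)$$
that preserves all matrices. It is $\Lambda$-linear and compatible with composition. Moreover $\Ext^i(\cS_P,\cS_Q)=0$ for $i\ne0$.
\end{cor}
\begin{proof}
In \eqref{eq:word}, use the merges of Proposition~\ref{prop:merge} for the inclusions $P_{i-1}\subset Q_i$. For $P_k\subset Q$ use a composite of such merges; the intermediate Levi subgroups lie in $\cM$, and the composite has matrix \eqref{eq:mergematrix} because $\tau$ is multiplicative. Then $b_{P,Q^j}(f)$ and $\hat b_{P,Q^j}(f)$ have the same matrices. Propositions~\ref{prop:autbasis} and~\ref{prop:galbasis} give a linear bijection that preserves matrices. Since matrices determine morphisms, it is unique and respects composition. The last assertion is part of Proposition~\ref{prop:geom}.
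\end{proof}

\section{The categorical correspondence in families}\label{sec:main}

Let $A$ be a Noetherian $\Lambda$-algebra. We write $\IndCoh(\cX_{G,A})$ for the ind-completion of the stable $\infty$-category of bounded coherent complexes with quasi-compact support on $\cX_G\otimes_\Lambda A$. Let $D_\cM(G,A)$ be the localizing subcategory of the derived $\infty$-category $D(\Rep_AG)$ generated by the $\Pi_P\otimes A$ with $M\in\cM$. For a Levi subgroup $L$, define $D_\cM(L,A)$ using the members of $\cM$ contained in $L$.

\begin{thm}\label{thm:criterion}
Suppose that $\cM$ satisfies {\rm (A)} and {\rm (B)}. Then there is a fully faithful functor
$$\cL_G:D_\cM(G,A)\to\IndCoh(\cX_{G,A})$$
that preserves colimits and compact objects. For $M\in\cM$ it takes $\Pi_P\otimes A$ to $\cS_P\otimes A$, compatibly with $E_M\cong R_M$. For every parabolic subgroup $Q$ there is an isomorphism of functors $\cL_G\circ i_Q\cong\Eis_Q\circ\cL_L$.
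\end{thm}
\begin{proof}
For $K\subset I_F^+$ as in section~\ref{sec:stacks}, the idempotent of $\cX_M^K$ cuts out summands $\Pi_P^K$ and $\cS_P^K$. At any general point these idempotents have the same scalar matrix for all $P$, so they commute with all morphisms. The complex $\cS_P^K$ is compact in $\IndCoh$. The representation $\Pi_P^K$ is finitely generated and projective, by (b) and (c). By Corollary~\ref{cor:hom},
$$\RHom(\Pi_P^K,\Pi_Q^K)\cong\RHom(\cS_P^K,\cS_Q^K),$$
and this is a torsion-free $\Lambda$-module placed in degree zero.

Both sides commute with $\otimes^{\rm L}_\Lambda A$. On the right this is because $A$ has a two-term projective resolution over $\Lambda$, and $\RHom(\cS_P^K,-)$ commutes with direct sums of uniformly bounded complexes. So the $\Pi_P^K\otimes A$ and the $\cS_P^K\otimes A$ span equivalent ordinary additive categories of compact objects, with no morphisms of nonzero degree. Call this category ${\mathcal A}_G$. By Morita theory~\cite{SS}, the localizing subcategory generated on either side is the derived category of ${\mathcal A}_G$-modules. This defines $\cL_G$.

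Hypotheses (A) and (B) pass to $L$, and we take $r_Q\Gamma$ as its Gelfand--Graev representation. For $P\subset Q$ we then have $i_Q\Pi_{P\cap L}=\Pi_P$ by transitivity, and $\Eis_Q\cS_{P\cap L}=\cS_P$ by base change. Let $a$ be a morphism in ${\mathcal A}_L$ defined over $\Lambda$. At a general point $\xi$, both $i_Q(a)$ and $\Eis_Q(a)$ have block diagonal matrices. The blocks are indexed by $Q'\in\cF_Q(\xi)$, and are the matrices of $a$ at $\xi_{Q'}$. So the two functors ${\mathcal A}_L\to{\mathcal A}_G$ agree. A colimit-preserving functor on $D_\cM(L,A)$ is determined by its restriction to ${\mathcal A}_L$, and the last assertion follows.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:GL}
Let $F$ be a $p$-adic field, let $n\ge1$, and let $A$ be a Noetherian $\ZZ[\mu_{4p^\infty},\frac1p]$-algebra. There is a fully faithful functor
$$\cL:D(\Rep_A\GL_n(F))\to\IndCoh(\cX_{\GL_n,A})$$
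that preserves colimits and compact objects, and has the following properties:
\begin{enumerate}
\item $\cL(\Gamma\otimes A)\cong\cO$, and the induced isomorphism of endomorphism rings is the one that interpolates the local Langlands correspondence;
\item the same holds for all Levi subgroups, and $\cL\circ i_P\cong\Eis_P\circ\cL_M$ for all $P$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $\Lambda=\Lambda_0$, and let $\cM$ consist of all Levi subgroups. We first check (A). The groups $\pi_1(\hat M)$ are torsion-free. In each bounded range of depths, the local Langlands correspondence identifies $R_M\otimes\CC$ with $E_M\otimes\CC$, with the required compatibilities. It commutes with the automorphisms of $\CC$ that fix $\sqrt q$~\cite{Hen}, so this identification descends to the fraction field of $\Lambda$. The theorem of Helm and Moss (\cite{HM}; see~\cite[\S1.1]{DHKM3} for this formulation) says that the lattices $R_M$ and $E_M$ agree after base change to $\overline\ZZ_\ell$, for every $\ell\ne p$. (It is stated for a single general linear group, and passes to products by taking tensor products.) By faithful flatness they agree at every prime of $\Lambda$, and so they are equal.

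For general linear groups, the local coefficient of a pair of irreducible generic representations equals, up to sign, their Rankin--Selberg $\gamma$-factor~\cite[Theorem 5.1]{Sh1}. The local Langlands correspondence preserves these factors and commutes with duals. This gives (B).

By Theorem~\ref{thm:criterion}, it remains to show that the projective objects $\Pi_P$ generate $\Rep_\Lambda\GL_n(F)$. Let $V\neq0$, and choose $P$ minimal with $r_{\bar P}V\ne0$. Then $r_{\bar P}V$ is cuspidal, so by the Bernstein--Zelevinsky filtration its top derivative is nonzero. The functor $\Hom_M(\Gamma_M,-)$ detects the top derivative~\cite{He1}, as we may check after extending scalars to each $\overline\ZZ_\ell$. By (a) and (c),
$$\Hom_G(\Pi_P,V)=\Hom_M(\Gamma_M,r_{\bar P}V)\neq0.\qedhere$$
\end{proof}

The proof also describes the abelian category without reference to derived geometry. For standard $P\subset Q$, taking global sections of the merge gives a {\em transfer} $R_M\to R_L$. By \eqref{eq:mergematrix} and \eqref{eq:taugamma}, for $\GL_a\times\GL_b\subset\GL_{a+b}$ it sends $f$ to the function whose value at a general semisimple $\rho$ is
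$$\sum_{\substack{\rho=\rho_1\oplus\rho_2\\ \dim\rho_1=a}}f(\rho_1,\rho_2)\,\frac{\det\bigl(\Phi-q\mid\Hom_{I_F}(\rho_2,\rho_1)\bigr)}{\det\bigl(\Phi-1\mid\Hom_{I_F}(\rho_2,\rho_1)\bigr)}.$$

\begin{cor}\label{cor:algebra}
Let $R_M^K=H^0(\cX_M^K,\cO)$, and consider $\bigoplus_MR_M^K$, with $M$ running over the standard Levi subgroups of $\GL_n$. Let ${\mathcal A}^K$ be the algebra of $\Lambda_0$-linear endomorphisms of this module generated by multiplications by elements of the $R_M^K$, restrictions $R_L^K\to R_M^K$, and transfers $R_M^K\to R_L^K$. Then the direct factor of $\Rep_{\Lambda_0}\GL_n(F)$ corresponding to parameters trivial on $K$ is equivalent to the category of right ${\mathcal A}^K$-modules.
\end{cor}
\begin{proof}
The sum of the $\Pi_P^K$ over standard $P$ is a finitely generated projective generator of this factor. Its endomorphism ring acts faithfully on $\bigoplus_P\Hom(\Gamma,\Pi_P^K)=\bigoplus_MR_M^K$, since this action determines the matrices. By Propositions~\ref{prop:autbasis} and~\ref{prop:merge} its image is ${\mathcal A}^K$.
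\end{proof}

Finally, the hypotheses of Theorem~\ref{thm:criterion} involve a correspondence only for the members of $\cM$. The theorem therefore applies even to groups for which no local Langlands correspondence is known.

\begin{thm}\label{thm:ps}
The conclusion of Theorem~\ref{thm:criterion} holds for every Noetherian $\ZZ[\mu_{4p^\infty},\frac1p]$-algebra $A$ in each of the following cases:
\begin{enumerate}
\item $G$ is any quasi-split group, and $\cM=\{T\}$;
\item $G$ is $\operatorname{Sp}_{2n}$ or split $\operatorname{SO}_{2n+1}$, and $\cM$ consists of the Levi subgroups conjugate into the Siegel Levi subgroup.
\end{enumerate}
\end{thm}
\begin{proof}
In the first case, the GIT quotient of $X_T^K$ is a diagonalizable group scheme, so it is determined by its complex fiber. Langlands' correspondence for tori identifies this fiber with the character group of a quotient of $T$ by a compact open subgroup, and these subgroups shrink to the identity with $K$. Since $E_T$ is the inverse limit of the group algebras of these quotients, (A) follows. The local coefficients of principal series are Artin $\gamma$-factors up to a nonzero constant~\cite{KS}, which gives (B).

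In the second case the members of $\cM$ are products of general linear groups, and the Weyl group acts by permuting and dualizing the factors. So (A) follows as in Theorem~\ref{thm:GL}. By~\cite[Theorem 3.5]{Sh2}, the local coefficients that occur are products of Rankin--Selberg, standard, exterior square and symmetric square $\gamma$-factors. These agree with the Artin factors, by~\cite{CST} in the last two cases. This gives (B).
\end{proof}

\begin{cor}
Let $G$ be quasi-split and tamely ramified, with pro-$p$ Iwahori subgroup $I_1$. Let $\cS_B^{\rm tame}$ be the summand of $\cS_B$ supported on tame parameters. For $A$ as above, $\RHom(\cS_B^{\rm tame}\otimes A,\cS_B^{\rm tame}\otimes A)$ lies in degree zero, and is isomorphic to the Hecke algebra $\End_{A[G]}(\cInd_{I_1}^GA)$.
\end{cor}
\begin{proof}
Take $I_1$ in good position with respect to $T$, and put $T_1=T\cap I_1$. Tame parameters for $T$ correspond to characters of $T/T_1$, so $\cS_B^{\rm tame}\otimes A$ is the image under $\cL_G$ of $i_B\cInd_{T_1}^TA$. As $p$ is invertible, the Hecke operators of the elements of $T$ at level $I_1$ are invertible, and Jacquet's lemma gives $V^{I_1}\cong(r_{\bar B}V)^{T_1}$ for all $V$. By (c), $i_B\cInd_{T_1}^TA\cong\cInd_{I_1}^GA$.
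\end{proof}

\end{document}
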